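# The Heegard–Berger bound is not tight, and the worst-case ratio of Marton's bound is exactly 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether the Heegard–Berger rate is optimal for source coding with two decoders has been open since 1985. We show that it is not, and that the loss is unbounded. Our code treats each decoder's side-information sequence as a "vending machine": the first layer of the message only tells the decoders which samples to read together.

The same construction determines the worst case of Marton's inner bound for the two-receiver broadcast channel, for which only a very small, computer-certified gap was known. Marton's sum rate is always at least 3/4 of the sum capacity, and 3/4 is best possible. It remains best possible for every finite-letter extension of the bound. No proof uses a computer.

## 1. Problems and results

Logarithms are to base 2, and all alphabets are finite.

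### 1.1 Source coding with two decoders

Let $(X_i,Y_i,Z_i)$ be i.i.d. An encoder sees $X^n$ and sends one message to two decoders, which have side information $Y^n$ and $Z^n$ respectively. Each decoder must meet its own distortion constraint. Let $R$ be the optimal rate. Heegard and Berger [3] proved that $R\le R_{\rm HB}$, where

$$R_{\rm HB}=\min\Big[\max\{I(W;X|Y),I(W;X|Z)\}+I(U;X|W,Y)+I(V;X|W,Z)\Big].\tag{1}$$

The minimum is over Markov chains $(U,V,W)-X-(Y,Z)$ such that a function of $(U,W,Y)$ meets the first distortion constraint and a function of $(V,W,Z)$ meets the second. Let $R_{\rm HB}^{(n)}$ be (1) applied to blocks of $n$ letters, divided by $n$. Then $R\le R^{(n)}_{\rm HB}\le R_{\rm HB}$.

**Previous results.** Formula (1) is the best known single-letter upper bound. It is tight in several cases:

- degraded side information [3];
- lossless recovery of $X$ at both decoders (Sgarro [4]);
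- products of reversely degraded sources (Watanabe [5]);
- a class of conditionally less noisy sources (Timo, Oechtering and Wigger [6]);
- degraded reconstruction sets (Benammar and Zaidi [7]).

Tightness in general is stated as a long-standing open problem in [5, 6]. The counterexample of Timo, Chan and Grant [8] concerns a different question, the validity of the bound for three or more decoders.

Call an instance *lossless* if the decoders must recover functions $S=S(X)$ and $T=T(X)$, respectively, with vanishing Hamming distortion. Write $I_1=I(X;Y)$ and $I_2=I(X;Z)$.

**Theorem 1.**

(a) There is a lossless instance with $R\le175.5$ and $R_{\rm HB}>181$. There is a sequence of lossless instances with $R_{\rm HB}\to\infty$ and $R\le(\frac78+o(1))R_{\rm HB}$.

(b) Every lossless instance satisfies $R_{\rm HB}-R\le\frac14(I_1+I_2)$.

(c) For every $\varepsilon\in(0,\frac14)$ there are fixed alphabets on which, for every $n$, some lossless instance satisfies
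$$R_{\rm HB}^{(n)}-R\ge(\tfrac14-\varepsilon)(I_1+I_2)>0 .$$

### 1.2 The broadcast channel

For a memoryless channel $\Gamma$ from $X$ to $(Y,Z)$, Marton's region [9] (in the form given in [10]) is the closure of the set of nonnegative triples satisfying

$$\begin{aligned}
R_0&\le\min\{I(W;Y),I(W;Z)\},\\
R_0+R_1&\le I(U,W;Y),\qquad R_0+R_2\le I(V,W;Z),\\
R_0+R_1+R_2&\le\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W)
\end{aligned}\tag{2}$$

for some $(U,V,W)-X-(Y,Z)$. Here $R_0$ is the common rate. Every such triple is achievable.

Let $M$ be the largest $R_1+R_2$ in this region. Let $M_n$ be the same quantity for $n$ uses of $\Gamma$, divided by $n$. If $C$ is the sum capacity, then $M\le M_n\le C$.

**Previous results.** Huang, Liu and Liu [10] recently proved that $M_2>M$ for some channel. Their proof uses interval arithmetic to certify a two-letter gain of about $2.8\times10^{-6}$ nats at a fixed input law. They then remove the input constraint, obtaining an example with $3\cdot2^{2{,}000{,}000}$ inputs. In the other direction, serving only one receiver gives $M\ge C/2$. To my knowledge, it was not known how large the loss can be, or whether some fixed $n$ always gives $M_n=C$.

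**Theorem 2.**

(a) For every channel and every achievable $(R_0,R_1,R_2)$, the triple $(R_0,\frac34R_1,\frac34R_2)$ lies in Marton's region. In particular, $M\ge\frac34C$.

(b) For every $\varepsilon>0$ there are fixed alphabets on which, for every $n$, some channel has $C>0$ and $M_n\le(\frac34+\varepsilon)C$. Hence
$$\inf_{\Gamma:\,C>0}\frac{M_n}{C}=\frac34\qquad\text{for every }n.$$

(c) There is a channel with $M<168$ and $C\ge173.5$. There is a sequence of channels with $|\mathcal X|\to\infty$ and $C-M\ge(\frac1{14}-o(1))\log|\mathcal X|$. For every fixed $n$, the gap $C-M_n$ is unbounded.

By (b), no finite-letter extension of Marton's bound equals capacity in general, even if the number of letters may depend on the alphabet sizes.

### 1.3 The idea

In source coding with a side-information vending machine, introduced by Permuter and Weissman [2] and extended to networks by Ahmadi and Simeone [1], the message has two roles. A first layer selects actions that determine which side information the decoder obtains. A second layer is binned against that side information.

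The Heegard–Berger problem has no actions, but we can supply them. The action at position $i$ will be a list of *other positions that carry the same source letter*. By reading its side information at those positions, a decoder obtains fresh measurements of $X_i$. One action sequence serves both decoders, although they measure different things. In the broadcast channel, the encoder creates the repeated letters itself.

To prevent single-letter schemes from imitating this, we let $X=(S,T)$ be an edge of a random bipartite graph. The mutual information between $S$ and $T$ then cannot be extracted as a common part, a phenomenon that goes back to Gács and Körner [12]. Playing a random object against a strategy correlated across copies is also the pattern of counterexamples for parallel repetition [13] and for quantum channels [14].

## 2. The construction

Fix an even integer $c\ge2$ and an integer $k\ge2$. Put
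$$q=2^c,\quad m=2^{c/2},\quad \Omega=\mathbb F_q^k,\quad N=q^k,\quad K=kc+5,\quad h=2kc-\tfrac c2-1.$$
For a bipartite graph $G\subseteq\Omega\times\Omega$, write $e(A,B)=|G\cap(A\times B)|$.

**Lemma 3.** There is a graph $G$ with $|G|=2^h$ such that
$$e(A,B)\le K(|A|+|B|)\quad\text{whenever }\min\{|A|,|B|\}\le m.\tag{3}$$

*Proof.* Include each pair independently with probability $1/m$. Suppose $|A|+|B|=j$ and $\min\{|A|,|B|\}\le m$. Then
$$\mathbb E\,2^{e(A,B)}=(1+1/m)^{|A||B|}\le \mathrm e^{j}.$$
Since $2^K=32N$, Markov's inequality gives $\Pr[e(A,B)>Kj]\le(\mathrm e/(32N))^j$. There are at most $(2N)^j$ such pairs $(A,B)$. So (3) fails with probability at most $\sum_{j\ge1}(\mathrm e/16)^j<1/4$.

The number of edges has mean $\mu=N^2/m\ge16$ and variance at most $\mu$. By Chebyshev's inequality, it is below $\mu/2=2^h$ with probability at most $1/4$. Take a graph avoiding both bad events and delete surplus edges. ∎

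Fix one such $G$ for each $(c,k)$. Let $\theta\in(0,1]$ be the reciprocal of an integer.

**The channel $\Gamma_\theta$.** The input is an edge $X=(S,T)\in G$. With probability $1-\theta$, both outputs are an erasure symbol. Otherwise the channel draws $L$ uniformly from $\Omega$ and outputs
$$Y=(L,\ L\cdot S),\qquad Z=(L,\ L\cdot T),$$
where the dot product is over $\mathbb F_q$. The alphabets do not depend on $\theta$.

**The source.** Let $X$ be uniform on $G$, and let $(Y,Z)$ be the outputs of $\Gamma_\theta$. Decoder 1 wants $S$ and decoder 2 wants $T$. Note that $H(X)=h$ and $I_1,I_2\le\theta c$.

**Theorem 4.** Define
$$a_n=\frac{3c}2+\log K+10+2c(n-1)\theta,\qquad b=2c-\frac{c+6}{2k}-c\sqrt{\frac{1-\theta}{k}}.$$
The channel and source above satisfy
$$C\ge\theta b,\qquad R\le h-\theta b,\tag{4}$$
and, for every $n$,
$$M_n\le\theta a_n,\qquad R_{\rm HB}^{(n)}\ge h-\theta a_n.\tag{5}$$

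We prove (4) in Section 3 and (5) in Section 4. Section 5 chooses the parameters. Section 6 proves the universal bounds, Theorems 1(b) and 2(a).

## 3. The codes

### 3.1 Pooling observations

Put $r=k/\theta$, and suppose one letter $(S,T)$ is observed through $r$ independent uses of $\Gamma_\theta$. Let $\mathcal N$ be the subspace of all $v\in\Omega$ such that $L\cdot v=0$ for every unerased $L$. Then $Y^r$ determines the coset $S+\mathcal N$, and $Z^r$ determines $T+\mathcal N$. Put $\rho=\mathbb E\log|\mathcal N|$.

The number $\nu$ of unerased uses has mean $k$ and variance $k(1-\theta)$. Also
$$\mathbb E\big[\,|\mathcal N|\ \big|\ \nu\big]=1+(q^k-1)q^{-\nu}\le2q^{(k-\nu)^+}.$$
Jensen's inequality gives
$$\rho\le1+c\,\mathbb E(k-\nu)^+=1+\tfrac c2\,\mathbb E|\nu-k|\le1+\tfrac c2\sqrt{k(1-\theta)}.$$
Substituting the values of $h$ and $r$, we obtain
$$\frac{h-2\rho}{r}\ge\theta b.\tag{6}$$

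### 3.2 The source code

Let the blocklength $\ell$ tend to infinity, with all other parameters fixed.

**Header.** For each letter of $G$, the encoder removes fewer than $r$ of its occurrences, so that the remaining count is divisible by $r$. It sends the removed positions and letters using $O(\log\ell)$ bits. There remain $rg$ positions, where $\ell/r-|G|\le g\le\ell/r$.

**Control layer.** Say that a partition of these positions into $g$ groups of size $r$ *matches* a sequence if the sequence is constant on each group. We construct a short list of partitions by Ahlswede's covering argument [15].

Fix a sequence of length $rg$ and type $\pi$ whose letter counts are divisible by $r$. Permute its positions uniformly at random and cut them into consecutive groups. Let $\mathcal T_j(\pi)$ be the set of sequences of length $j$ and type $\pi$. The permuted sequence is uniform on $\mathcal T_{rg}(\pi)$, and exactly $|\mathcal T_g(\pi)|$ members of that set are constant on the groups. By the standard bounds on type classes, the probability of a match is
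$$\frac{|\mathcal T_g(\pi)|}{|\mathcal T_{rg}(\pi)|}\ge(g+1)^{-|G|}\,2^{-(r-1)gH(\pi)}\ge(g+1)^{-|G|}\,2^{-(r-1)gh}=:\gamma .$$

Draw $\lceil\ell h/\gamma\rceil$ such partitions independently. A given sequence is matched by none of them with probability at most $\mathrm e^{-\ell h}$. There are at most $2^{\ell h}$ sequences, so some list contains a match for every sequence whose letter counts are divisible by $r$.

Fix such a list for each $g$. The encoder sends the index of the first matching partition, using at most $\ell h(1-1/r)+O(\log\ell)$ bits.

**Binning layer.** Decoder 1 pools its side information within each group. This confines the $S$-value of group $j$ to a known coset of a subspace $\mathcal N_j$.

The partition depends only on $X^\ell$, while the erasures and the vectors $L$ are independent of $X^\ell$. Hence, given $X^\ell$, the $\mathcal N_j$ are i.i.d. copies of $\mathcal N$. Fix $\delta>0$. By the weak law of large numbers, with probability tending to 1 the decoder has at most $2^{g(\rho+\delta)}$ candidates for the vector of the $g$ values.

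The encoder sends a random bin index of this vector, of length $\lceil g(\rho+2\delta)\rceil$ bits. When the candidate list has the stated size, a wrong candidate shares the bin with probability at most $2^{-g\delta}$. The encoder does the same for $T$ and decoder 2. Some fixed choice of bins therefore has vanishing error probability.

Adding the rates, letting $\delta\to0$ and using (6), we get
$$R\le h\Big(1-\frac1r\Big)+\frac{2\rho}r\le h-\theta b .$$

### 3.3 The channel code

Apply (2) to $r$ uses of $\Gamma_\theta$. Send one uniformly distributed edge $(S,T)$ in all $r$ uses, and take $U=S$, $V=T$ and $W$ constant. Then
$$rC\ge I(S;Y^r)+I(T;Z^r)-I(S;T)=h-H(S|Y^r)-H(T|Z^r)\ge h-2\rho .$$
Together with (6), this proves (4).

## 4. The limits of the single-letter formulas

### 4.1 Splitting the graph

**Lemma 5.** Let $\alpha,\beta$ be nonnegative functions on $\Omega$, each with sum at most 1. Then $G$ can be partitioned into $G_0,G_1,G_2$ so that:

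1. $\sum_{(s,t)\in G_0}\alpha(s)\beta(t)\le2K/m$;
2. each left vertex $s$ lies in at most $4K$ edges of $G_1$;
3. each right vertex $t$ lies in at most $4K$ edges of $G_2$.

*Proof.* Let $A=\{s:\alpha(s)>1/m\}$ and $B=\{t:\beta(t)>1/m\}$. Both sets have size at most $m$. Let $G_0$ consist of the edges $(s,t)$ with $s\notin A$ and $t\notin B$.

The functions $\alpha1_{A^c}$ and $\beta1_{B^c}$ lie in the polytope $\{f:0\le f\le1/m,\ \sum f\le1\}$. Since $m$ is an integer, its vertices are the functions $\frac1m1_{A'}$ with $|A'|\le m$. The sum in item 1 is bilinear in these two functions. By (3), it is therefore at most $K\cdot2m/m^2=2K/m$.

For any left set $A'$ and right set $B'$, the number of edges of $G\setminus G_0$ between them is at most
$$e(A'\cap A,B')+e(A',B'\cap B)\le2K(|A'|+|B'|).$$
So every nonempty induced subgraph of $G\setminus G_0$ has a vertex of degree at most $4K$. Delete such vertices one at a time. When a left vertex is deleted, put its remaining edges in $G_1$. When a right vertex is deleted, put its remaining edges in $G_2$. ∎

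### 4.2 The entropy of a random linear measurement

For an $\Omega$-valued variable $S$ and any variable $U$, define
$$\eta(S|U)=H(L\cdot S\mid L,U),$$
where $L$ is uniform on $\Omega$ and independent of all other variables. Define $\eta(S)$, and $\eta$ conditioned on an event, in the same way. Clearly $0\le\eta(S)\le\min\{c,H(S)\}$.

The next lemma is a variant of the usual universal-hashing estimate [16].

**Lemma 6.** Given $(U,S)$, set $\tilde S=S$ if $P_{S|U}(S|U)\ge1/q$, and $\tilde S=\bot$ otherwise. Then
$$H(\tilde S|U)+c\Pr[\tilde S=\bot]\le\eta(S|U)+2 .$$

*Proof.* It suffices to prove this conditionally on each value of $U$. Let $p$ be the conditional law of $S$, and let $p_\bot$ be the conditional probability of $\bot$. For $s'\ne s$ we have $\Pr[L\cdot s'=L\cdot s]=1/q$. Jensen's inequality gives
$$\begin{aligned}
\eta(S)&=\sum_sp(s)\,\mathbb E_L\Big[-\log\sum_{s'}p(s')\,1\{L\cdot s'=L\cdot s\}\Big]\\
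&\ge-\sum_sp(s)\log\big(p(s)+1/q\big)\\
&\ge\sum_{s:\,p(s)\ge1/q}p(s)\log\frac1{p(s)}+c\,p_\bot-1 .
\end{aligned}$$
The last sum equals $H(\tilde S)-p_\bot\log(1/p_\bot)$, which is at least $H(\tilde S)-1$. ∎

### 4.3 The key inequality

**Proposition 7.** For every joint law of $(U,V,S,T)$ with $(S,T)\in G$,
$$\tfrac12\big(\eta(S)+\eta(T)\big)-\eta(S|U)-\eta(T|V)-I(U;V)\le\tfrac c2+\log K+10 .$$

*Proof.* Form $\tilde S$ from $(U,S)$ and $\tilde T$ from $(V,T)$ as in Lemma 6. Let $P$ be the law of $(\tilde S,\tilde T)$, and let $Q$ be the product of its marginals. Apply Lemma 5 with $\alpha(s)=\Pr[\tilde S=s]$ and $\beta(t)=\Pr[\tilde T=t]$.

Define $\Theta=j$ if $(\tilde S,\tilde T)\in G_j$, for $j=0,1,2$. Define $\Theta=3$ if $\tilde S$ or $\tilde T$ equals $\bot$. For each value $j$ of positive probability, put
$$d_j=D\big(P(\,\cdot\mid\Theta=j)\,\big\|\,Q\big),\qquad u_j=\tfrac12\big(\eta(S|\Theta=j)+\eta(T|\Theta=j)\big).$$

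Since $\Theta$ is a function of $(\tilde S,\tilde T)$,
$$\mathbb E\,d_\Theta=I(\tilde S;\tilde T)+H(\Theta)\le I(\tilde S;\tilde T)+2.\tag{7}$$
Conditioning on $\Theta$ lowers an entropy by at most $H(\Theta)$, so
$$\tfrac12\big(\eta(S)+\eta(T)\big)\le\mathbb E\,u_\Theta+2.\tag{8}$$

We claim that
$$u_j\le d_j+\tfrac c2+\log(4K)+c\,1\{j=3\}.\tag{9}$$

*Case $j=0$.* The conditional law is supported on $G_0$. Thus $d_0\ge-\log Q(G_0)\ge c/2-\log(2K)$, while $u_0\le c$.

*Case $j=1$.* Here $(\tilde S,\tilde T)=(S,T)$, and given $S$ there are at most $4K$ possible values of $T$. The divergence of a joint law from any product law is at least its mutual information. Hence
$$d_1\ge I(S;T|\Theta=1)\ge H(T|\Theta=1)-\log(4K).$$
On the other hand, $u_1\le c/2+H(T|\Theta=1)$.

*Case $j=2$.* This is symmetric to the case $j=1$.

*Case $j=3$.* We have $u_3\le c$ and $d_3\ge0$.

This proves (9). Combining (7), (8) and (9) gives
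$$\tfrac12\big(\eta(S)+\eta(T)\big)\le I(\tilde S;\tilde T)+c\Pr[\Theta=3]+\tfrac c2+\log K+6 .$$
Finally,
$$I(\tilde S;\tilde T)\le I(U,\tilde S;V,\tilde T)\le I(U;V)+H(\tilde S|U)+H(\tilde T|V),$$
and $\Pr[\Theta=3]\le\Pr[\tilde S=\bot]+\Pr[\tilde T=\bot]$. Two applications of Lemma 6 finish the proof. ∎

### 4.4 Proof of (5)

For a channel $\Gamma$, let $F(\Gamma)$ be the supremum, over all laws of $(U,V,W,X)$, of
$$\Phi=\tfrac12\big(I(W;Y)+I(W;Z)\big)+I(U;Y|W)+I(V;Z|W)-I(U;V|W).$$
We bound $F$ and then show that it controls both formulas.

**One use without erasures.** For $\Gamma_1$ we have $I(W;Y)=\eta(S)-\eta(S|W)$ and $I(U;Y|W)=\eta(S|W)-\eta(S|U,W)$, and likewise for $Z$. Therefore
$$\begin{aligned}
\Phi={}&\tfrac12\big(\eta(S)+\eta(T)\big)\\
&+\Big[\tfrac12\big(\eta(S|W)+\eta(T|W)\big)-\eta(S|U,W)-\eta(T|V,W)-I(U;V|W)\Big].
\end{aligned}$$
The first term is at most $c$. Applying Proposition 7 conditionally on each value of $W$ bounds the bracket. So
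$$F(\Gamma_1)\le\tfrac{3c}2+\log K+10.\tag{10}$$

**Several uses with erasures.** In $n$ uses of $\Gamma_\theta$, let $E$ be the set of unerased positions. It is independent of $(U,V,W,X^n)$ and known to both receivers. So $\Phi$ is the average over $E$ of the same expression with outputs $(Y_E,Z_E)$. That expression is:

- at most $0$ if $E$ is empty;
- at most $F(\Gamma_1)$ if $|E|=1$;
- at most $I(U,W;Y_E)+I(V,W;Z_E)\le2c|E|$ in every case.

Now $\Pr[|E|=1]\le n\theta$, and
$$\mathbb E\big[|E|\,1\{|E|\ge2\}\big]\le\mathbb E\big[|E|(|E|-1)\big]=n(n-1)\theta^2 .$$
With (10), this gives
$$F(\Gamma_\theta^{\otimes n})\le n\theta a_n.\tag{11}$$

**Marton's bound.** The minimum of two numbers is at most their average. So (2) and (11) give $M_n\le\theta a_n$.

**The Heegard–Berger bound.** Take any $(U,V,W)$ admissible in (1). Then $S$ is a function of $X$ and also a function of $(U,W,Y)$. Hence $I(U;X|W,Y)\ge H(S|W,Y)$. Similarly, $I(V;X|W,Z)\ge H(T|W,Z)$. The objective in (1) is thus at least
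$$I(W;X)-\tfrac12\big(I(W;Y)+I(W;Z)\big)+H(S|W,Y)+H(T|W,Z).$$
Since $X=(S,T)$, we have $H(S|W)+H(T|W)=H(X|W)+I(S;T|W)$. The last display therefore equals
$$H(X)-\Big[\tfrac12\big(I(W;Y)+I(W;Z)\big)+I(S;Y|W)+I(T;Z|W)-I(S;T|W)\Big],$$
which is at least $h-F(\Gamma_\theta)$.

The same argument on blocks gives $nR_{\rm HB}^{(n)}\ge nh-F(\Gamma_\theta^{\otimes n})$. By (11), this proves (5) and completes the proof of Theorem 4. ∎

## 5. Choosing the parameters

**First choice: $k=2$ and $\theta=1$.** Then $\log|\mathcal X|=h=\frac72c-1$, and Theorem 4 reads
$$C\ge\tfrac74c-\tfrac32,\qquad M\le\tfrac32c+\log(2c+5)+10,$$
$$R\le\tfrac74c+\tfrac12,\qquad R_{\rm HB}\ge2c-\log(2c+5)-11 .$$
Taking $c=100$ and using $\log205<8$ gives the numerical examples. Letting $c\to\infty$ gives the constants $7/8$ and $1/14$. This proves Theorem 1(a) and the first two claims of Theorem 2(c).

**Second choice: $k=c$ and $\theta=1/(nc)$.** Then
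$$b\ge2c-\sqrt c-2,\qquad a_n\le\tfrac32c+\log(c^2+5)+12 .$$
As $c\to\infty$, uniformly in $n$,
$$\frac{M_n}{C}\le\frac{a_n}{b}\le\frac34+o(1),\qquad R_{\rm HB}^{(n)}-R\ge\theta(b-a_n)\ge\Big(\frac14-o(1)\Big)2\theta c .$$
We have $0<I_1+I_2\le2\theta c$, and the alphabets depend only on $c$. This proves Theorem 1(c) and the first claim of Theorem 2(b). The value of the infimum then follows from Theorem 2(a).

**Third choice: $k=c$ and $\theta=1/(8n)$.** Then $b\ge2c-o(c)$ and $a_n\le\frac74c+o(c)$. So $C-M_n\ge(c/4-o(c))/(8n)$, which is unbounded for fixed $n$. This completes Theorem 2(c).

## 6. The universal bounds

### 6.1 Proof of Theorem 2(a)

We use the outer bound of Nair and El Gamal [11]. It states that every achievable triple lies in the closure of the set of triples for which some $(U',V',W')-X-(Y,Z)$ satisfies
$$\begin{aligned}
R_0&\le\min\{I(W';Y),I(W';Z)\},\\
R_0+R_1&\le I(U',W';Y),\qquad R_0+R_2\le I(V',W';Z),\\
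R_0+R_1+R_2&\le I(U',W';Y)+I(V';Z|U',W'),\\
R_0+R_1+R_2&\le I(V',W';Z)+I(U';Y|V',W').
\end{aligned}$$
Marton's region is closed, so we may assume these inequalities hold. Put $A=(U',W')$ and $B=(V',W')$. By data processing, both $I(A;Y)+I(X;Z|A)$ and $I(B;Z)+I(X;Y|B)$ are at least $R_0+R_1+R_2$.

We mix two superposition codes, in the manner of randomized time division [17]. Toss an independent coin and set
$$(W,U,V)=\begin{cases}\big((0,A),\ \text{constant},\ X\big)&\text{with probability }\lambda,\\ \big((1,B),\ X,\ \text{constant}\big)&\text{with probability }1-\lambda.\end{cases}$$
Then $I(U;V|W)=0$. Since $W$ determines $W'$, the first constraint of (2) holds. Also
$$I(U,W;Y)=\lambda I(A;Y)+(1-\lambda)I(X;Y)\ge R_0+R_1,$$
and symmetrically $I(V,W;Z)\ge R_0+R_2$.

The right side of the last constraint of (2) is the smaller of the following two quantities:
$$\begin{aligned}
I(U,W;Y)+I(V;Z|W)&=\lambda\big[I(A;Y)+I(X;Z|A)\big]+(1-\lambda)I(X;Y)\\
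&\ge R_0+R_1+\lambda R_2,\\[2pt]
I(V,W;Z)+I(U;Y|W)&=(1-\lambda)\big[I(B;Z)+I(X;Y|B)\big]+\lambda I(X;Z)\\
&\ge R_0+(1-\lambda)R_1+R_2 .
\end{aligned}$$
If $R_1+R_2=0$, any $\lambda$ works. Otherwise take $\lambda=R_2/(R_1+R_2)$. Both lower bounds become
$$R_0+R_1+R_2-\frac{R_1R_2}{R_1+R_2}\ \ge\ R_0+\tfrac34(R_1+R_2).$$
So $(R_0,\frac34R_1,\frac34R_2)$ satisfies (2). ∎

### 6.2 Proof of Theorem 1(b)

For $W-X-(Y,Z)$, define
$$\begin{aligned}
f_1(W)&=I(W;X|Y)+H(S|W,Y)+H(T|W,Z),\\
f_2(W)&=I(W;X|Z)+H(S|W,Y)+H(T|W,Z).
\end{aligned}$$
Taking $U=S$ and $V=T$ in (1) shows that $R_{\rm HB}\le\max\{f_1(W),f_2(W)\}$. Moreover,
$$f_2(W)-f_1(W)=I(W;Y)-I(W;Z)\in[-I_2,\ I_1].\tag{12}$$

We first show that $\inf_Wf_1(W)\le R$, refining the converse argument of [6]. Fix $\delta>0$. By the definition of $R$ and Fano's inequality, there is a code of some length $n$ whose message $J$ satisfies
$$H(J)\le n(R+\delta),\qquad H(S^n|J,Y^n)\le n\delta,\qquad H(T^n|J,Z^n)\le n\delta .$$
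Put $J'=(J,S^n)$ and $A_i=(J',Y^{i-1},Z_{i+1}^n)$. Then $A_i-X_i-(Y_i,Z_i)$ is a Markov chain, and $A_i$ determines $S_i$. We have
$$n(R+2\delta)\ge I(J';X^n|Y^n)=I(J';X^n|Z^n)+I(J';Z^n)-I(J';Y^n).\tag{13}$$

Telescoping $H(Y^i,Z_{i+1}^n|J')$ over $i$, and using that the source is i.i.d., gives
$$I(J';Z^n)-I(J';Y^n)=\sum_i\big[I(A_i;Z_i)-I(A_i;Y_i)\big].\tag{14}$$

Next, $Y^{i-1}$ is conditionally independent of $X_i$ given $(J',T^n,X^{i-1},Z^n)$. Hence
$$\begin{aligned}
I(J';X^n|Z^n)+n\delta&\ge I(J',T^n;X^n|Z^n)\\
&=\sum_i\big[H(X_i|Z_i)-H(X_i|J',T^n,X^{i-1},Y^{i-1},Z^n)\big]\\
&\ge\sum_iI(A_i,T_i;X_i|Z_i)\\
&=\sum_i\big[I(A_i;X_i|Z_i)+H(T_i|A_i,Z_i)\big].
\end{aligned}\tag{15}$$
Combining (13), (14) and (15), we obtain
$$R+3\delta\ge\frac1n\sum_i\big[I(A_i;X_i|Y_i)+H(T_i|A_i,Z_i)\big]=f_1(A).$$
Here $A=(\tau,A_\tau)$, where $\tau$ is an independent uniform index and the source letter is $(X_\tau,Y_\tau,Z_\tau)$.

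By symmetry there is an auxiliary variable $B$ with $f_2(B)\le R+3\delta$. Using an independent coin, let $W=(0,A)$ with probability $\lambda$ and $W=(1,B)$ otherwise. Both $f_1$ and $f_2$ are affine under this mixing. So (12) gives
$$f_1(W)\le R+3\delta+(1-\lambda)I_2,\qquad f_2(W)\le R+3\delta+\lambda I_1 .$$
If $I_1+I_2=0$, letting $\delta\to0$ gives $R_{\rm HB}\le R$. Otherwise take $\lambda=I_2/(I_1+I_2)$ and let $\delta\to0$. This yields
$$R_{\rm HB}-R\le\frac{I_1I_2}{I_1+I_2}\le\frac{I_1+I_2}{4}.\qquad∎$$

## 7. What remains open

These results do not give a formula for $R$ or $C$. In Theorems 1(c) and 2(b) the alphabets are fixed, but the example depends on $n$ through $\theta$. I do not know whether a single finite channel has $M_n<C$ for all $n$. The supremum of $R_{\rm HB}/R$ is also undetermined. It is at least $8/7$ by Theorem 1, and at most 2 because (1) is no larger than the sum of the two Wyner–Ziv rates.
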